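\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{proposition}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{example}[theo]{Example}

\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\AL}{\mathcal{A}_{\Lambda}^{-\infty}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Entr}{Entr}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Zero sequences of Bloch functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We apply the covering method from the theory of premeasures to the zeros of
Bloch functions. A sequence in the unit disk is a finite union of Bloch zero
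sequences if and only if it satisfies Korenblum's entropy condition with the
majorant $\log\log(1/t)$. This yields a geometric description of the Blaschke
sets for the Bloch space. We also give a necessary and sufficient condition for
a sequence to be the zero sequence of a single Bloch function, and we show that
this property passes to subsequences.
\end{abstract}
\maketitle

\section{Introduction}

The Bloch space $\cB$ consists of the analytic functions $f$ on the unit disk
$\DD$ for which
$$
\|f\|_{\cB}=\sup_{z\in\DD}(1-|z|^2)|f'(z)|<\infty .
$$
All sequences below lie in $\DD$, have no limit points in $\DD$, and may contain
repetitions. Their unions are taken with multiplicities. We call $Z$ a
\emph{Bloch zero sequence} if some $f\in\cB\setminus\{0\}$ has exactly the zeros
$Z$. Our subject is the problem of describing these sequences.

The zeros of Bloch functions were studied by Anderson, Clunie and Pommerenke
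\cite{ACP} in 1974. Blaschke's condition is sufficient, since
$H^\infty\subset\cB$, but it is not necessary. Girela, Nowak and Waniurski
\cite{GNW} proved that the ordered zeros of a Bloch function with $f(0)\ne0$
satisfy $\prod_{k\le n}|a_k|^{-1}=O(\sqrt{\log n})$; see also \cite{No}. This
restriction involves only the moduli of the zeros. As far as we know, no
necessary and sufficient condition has been found, even up to finite unions.

Much more is known for spaces defined by the size of $|f|$. Korenblum \cite{K1}
described the zero sequences of functions of polynomial growth, which are the
finite unions of Bergman zero sequences, in terms of the entropy of subsets of
the circle. His condition was refined by Seip \cite{Se}. Horowitz \cite{Ho}
showed that a subsequence of a Bergman zero sequence is again one, and Luecking
\cite{Lu} gave a criterion in terms of harmonic majorants. Korenblum \cite{K3}
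also determined the Blaschke sets for Bergman spaces. The Bloch space is not
defined by the size of $|f|$. A Bloch function is bounded near its zeros, and its
logarithm is nearly constant on hyperbolic disks of fixed radius on which the
function is large.

In what follows we fix the majorant
$$
\Lambda(t)=\log\bigl(e+\log^+(1/t)\bigr),\qquad t>0,
$$
and consider the Korenblum type space $\AL$ of analytic functions with
$\log|f(z)|\le c\Lambda(1-|z|)$ for some $c>0$. This space is an algebra and it
contains $\cB$. Our main result, Theorem~\ref{main}, says that every zero
sequence of $\AL$ splits into finitely many Bloch zero sequences. Consequently,
the finite unions of Bloch zero sequences are characterized by an entropy
condition.

The method comes from the theory of premeasures, created by Korenblum
\cite{K1,K2} (see \cite[Chapter~7]{HKZ}) and extended to general majorants
$\Lambda$ by Hanine \cite{Ha}. There one has to distribute mass on the circle
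subject to bounds of the form $C|I|\Lambda(|I|)$ on arcs $I$. By a linear
programming lemma, the only obstruction is a simple covering of the circle, and
such coverings are controlled by $\Lambda$-entropy. Hanine used this idea to
describe cyclic vectors. We use it to distribute zeros among arcs, in an integral
version in which only two batches of zeros pass through any arc. The sparse grids
that we use go back to Roberts \cite{Ro}. To make a Bloch function small along a
batch we use bounded harmonic functions with small gradient, in the spirit of
\cite{AAN}.

The plan is as follows. Section~2 introduces the entropy condition and proves
the distribution lemma. Section~3 constructs the factors from which our Bloch
functions are built. In Section~4 we prove the main theorem and deduce that every
Bloch zero sequence lying in a set $S\subset\DD$ is a Blaschke sequence if and
only if
$$
\int_{\TT}\Lambda(\dist(\zeta,S))\,dm(\zeta)<\infty .
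$$
We then characterize the zero sequences of a single Bloch function. That
criterion is a monotone recursion rather than a density condition, and the
closing example shows that Korenblum's density cannot decide this question.

We write $m$ for normalized Lebesgue measure on $\TT=\partial\DD$, $|I|=m(I)$,
$d$ for the normalized arc distance, and $z^*=z/|z|$ (with $0^*=1$). The
\emph{mass} of a sequence $Y$ is $M(Y)=\sum_{a\in Y}(1-|a|)$. The letter $C$
stands for absolute constants, and $\asymp$ means comparability with absolute
constants.

\section{$\Lambda$-entropy and the distribution of zeros}

Let $F\subset\TT$ be finite and nonempty, with complementary arcs $I_n$. Put
$$
\Entr_\Lambda(F)=\sum_n|I_n|\Lambda(|I_n|),\qquad
S_F=\{z\in\DD:\ d(z^*,F)\le1-|z|\}.
$$
Since $\Lambda(st)\le\Lambda(s)+\Lambda(t)$, we have
\begin{equation}\label{entr}
\int_\TT\Lambda(d(\zeta,F))\,dm(\zeta)\le C\Entr_\Lambda(F).
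\end{equation}

\begin{defi}
The density $\kappa(Z)\in[0,\infty]$ of a sequence $Z$ is the infimum of the
numbers $\kappa>0$ such that
$$
\sup_F\bigl[M(Z\cap S_F)-\kappa\Entr_\Lambda(F)\bigr]<\infty ,
$$
where $F$ runs over the nonempty finite subsets of $\TT$.
\end{defi}

The next proposition is a version of Korenblum's necessary condition \cite{K1}.
We include a proof for completeness.

\begin{proposition}\label{nec}
Let $f\not\equiv0$ be analytic in $\DD$, with zero sequence $Z$, and let
$\log|f(z)|\le c\Lambda(1-|z|)+c'$, where $c,c'>0$. Then $\kappa(Z)\le Cc$.
\end{proposition}

\begin{proof}
Write $z=e^{2\pi i(x+it)}$ and view $u=\log|f|$ as a subharmonic function of
$(x,t)\in(\mathbb R/\mathbb Z)\times(0,\infty)$. It is integrable over $0<t<1$,
because $u^+$ is integrable there and the circular means of $u$ increase with
the radius.

Let $d(x)=d(e^{2\pi ix},F)$. On each interval $(\alpha,\beta)$ complementary to
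$F$ set
$$
\gamma(x)=\frac{(x-\alpha)^2(\beta-x)^2}{10(\beta-\alpha)^2}.
$$
Then $\gamma\in C^1$, $|\gamma'|\le1$, $|\gamma''|\le1$ and
$d^2/40\le\gamma\le d^2/10$. Fix a smooth $\chi\ge0$ that equals $1$ for
$t\le1/2$ and $0$ for $t\ge1$. For small $\delta>0$ let
$\psi=\chi(t)(t-\gamma(x)-\delta)_+$. This function has compact support. Its
Laplacian is the measure $(1+\gamma'^2)\,dx$ on the curve $t=\gamma(x)+\delta$,
plus a function bounded by $C$. By Green's formula and \eqref{entr},
$$
2\pi\sum_{a\in Z}\psi(a)\le2\int_0^1u^+(x,\gamma(x)+\delta)\,dx
+C\iint_{0<t<1}|u|\le Cc\Entr_\Lambda(F)+c'',
$$
where $c''$ does not depend on $F$ or $\delta$. At a point $a\in S_F$ we have
$d(x)\le1-|a|\le2\pi t$, so $t-\gamma(x)\ge t/2\ge(1-|a|)/(4\pi)$. Only finitely
many zeros have $t>1/2$. It remains to let $\delta\to0$.
\end{proof}

We now pass to a grid. Let $n_0$ be a large power of $2$, fixed once and for
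all, and put
$$
n_{j+1}=n_j^{50},\qquad \ell_j=2^{-n_j},\qquad
K_j=\tfrac1{32}\log n_j=50^jK_0 .
$$
Then $16K_j\le\Lambda(\ell_j)\le32K_j$. Let $\cD_j$ be the partition of $\TT$
into half-open dyadic arcs of length $\ell_j$; these are the arcs of
\emph{level} $j$. The words parent, child, ancestor and descendant refer to this
grid. For $Q\in\cD_j$, let $\zeta_Q$ be the midpoint of $Q$ and let
$$
s(Q)=K_j\ell_j\asymp|Q|\Lambda(|Q|).
$$
A point $a$ \emph{belongs} to $Q\in\cD_j$ if $a^*\in Q$ and
$\ell_{j+1}<1-|a|\le\ell_j$. It is \emph{under} $Q$ if it belongs to $Q$ or to a
descendant of $Q$.

A \emph{tree} is a family $T$ of arcs which contains the parent of each of its
members of positive level. We write $s(T)=\sum_{Q\in T}s(Q)$, and $Z(T)$ denotes
the part of $Z$ that belongs to arcs of $T$. Consider the condition
\begin{equation}\label{T}
M(Z(T))\le A\,s(T)+A'\qquad\text{for every finite tree }T,
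\end{equation}
with constants $A\ge1$ and $A'\ge0$.

\begin{lem}\label{tree}
If $\kappa(Z)<\infty$, then \eqref{T} holds with $A=1600(1+\kappa(Z))$ and some
$A'$.
\end{lem}

\begin{proof}
Let $F$ consist of the endpoints of the arcs of level $0$ and of all children of
arcs of $T$. If $a$ belongs to $Q\in T\cap\cD_j$, then
$d(a^*,F)\le\ell_{j+1}<1-|a|$. Hence $Z(T)\subset S_F$. Every arc complementary
to $F$ is, up to endpoints, an arc of level $0$ or a child of an arc of $T$.
Therefore $\Entr_\Lambda(F)\le32K_0+1600\,s(T)$.
\end{proof}

The following lemma is our substitute for the linear programming lemma. The tree
in its proof plays the role of the obstructing covering.

\begin{lem}\label{pack}
Let $Z$ be a finite sequence in $\{1-|z|\le\ell_0\}$ that satisfies \eqref{T}.
Then $Z$ can be partitioned into a part $Z_*$ and parts $Z_Q$, indexed by the
arcs of the grid, such that:
\begin{enumerate}
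\item[(a)] all points of $Z_Q$ are under $Q$, and $M(Z_Q)\le212A\,s(Q)$;
\item[(b)] $M(Z_*)\le2(AK_0+A')$;
\item[(c)] for each arc $R$, at most two of the parts $Z_Q$ with $Q\supset R$
contain a point under $R$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $D=106A$. We work upwards from the deepest level to which a point of $Z$
belongs. Each arc $Q$ receives a list of items. Every point belonging to $Q$ is
an item, and so is every nonempty bundle handed over by a child of $Q$. An item
is \emph{small} at $Q$ if its mass is at most $Ds(Q)$. Points belonging to $Q$
are small.

The arc $Q$ keeps small items, one at a time. It stops when the mass kept exceeds
$Ds(Q)$, in which case we call $Q$ \emph{full}, or when no small item is left.
The items kept form $Z_Q$. The other items are merged into one bundle $\beta_Q$,
which is handed to the parent of $Q$. The bundles of level $0$ form $Z_*$.

Property (a) is clear. A point under $R$ that is kept by a strict ancestor of
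$R$ lies in $\beta_R$, and bundles are never split. This gives (c).

To prove (b), let $T$ be the finite tree of those arcs $Q$ for which $\beta_Q$
and the bundles of all ancestors of $Q$ are nonempty. Put $\mu=M(Z(T))$. The
sequence $Z_*$, and all $Z_Q$ and $\beta_Q$ with $Q\in T$, are contained in
$Z(T)$. We estimate $s(T)$ by sorting the arcs of $T$.

The arcs of level $0$ contribute at most $K_0$. The full arcs contribute at most
$\mu/D$, and hence their children contribute at most $50\mu/D$.

Let $Q\in T\cap\cD_j$ be any other arc, and let $R$ be its parent. Neither $Q$
nor $R$ is full. The nonempty bundle $\beta_Q$ contains an item that is not small
at $Q$, so $M(\beta_Q)>Ds(Q)$. Bundles that are kept by the respective parents
are pairwise disjoint. Thus the arcs $Q$ for which $R$ keeps $\beta_Q$ contribute
at most $\mu/D$. If $R$ does not keep $\beta_Q$, then
$M(\beta_Q)>Ds(R)\ge2^jDs(Q)$. Bundles of the same level are disjoint, so these
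arcs contribute at most $\sum_{j\ge1}2^{-j}\mu/D=\mu/D$.

Altogether $s(T)\le K_0+53\mu/D$. Now \eqref{T} gives $\mu\le AK_0+A'+\mu/2$,
and (b) follows.
\end{proof}

\section{Harmonic functions with small gradient}

From now on $y=1-|z|$, and $P[\varphi]$ is the Poisson integral of $\varphi$.
Both the Poisson kernel and $y$ times its gradient are bounded by
$Cy/|\zeta-z|^2$. We use two consequences of this.

Let $\varphi$ have Lipschitz constant at most $L$ on $\TT$, with
$|\varphi|\le2$. Since $|\varphi(\xi)-\varphi(\zeta)|\le C(L|\xi-\zeta|)^{1/2}$,
we get
\begin{equation}\label{P1}
|P[\varphi](z)-\varphi(\zeta)|+y|\nabla P[\varphi](z)|\le C(L|z-\zeta|)^{1/2},
\qquad z\in\DD,\ \zeta\in\TT.
\end{equation}
Suppose in addition that $|\psi|\le2$, that $\psi$ has mean zero, and that $\psi$
is invariant under the rotation by $2\pi/N$. Then $\psi$ has a primitive bounded
by $C/N$, and integration by parts gives
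\begin{equation}\label{P2}
|P[\varphi\psi](z)|+y|\nabla P[\varphi\psi](z)|\le C\,\frac{L+1/y}{N}.
\end{equation}

\begin{lem}\label{osc}
For every $j\ge1$ there is a complex function $X_j$ on $\TT$, with
$3/8\le|X_j|\le2$, that has the following property. If $\eta:\TT\to[0,1]$ has
Lipschitz constant at most $1/\ell_{j-1}$ and $W=P[\eta X_j]$, then
\begin{enumerate}
\item[(a)] $|W(z)|+y|\nabla W(z)|\le C\ell_{j-1}$ whenever $y\ge\ell_{j-1}^3$;
\item[(b)] $|W(z)-(\eta X_j)(\zeta)|+y|\nabla W(z)|\le
C(\ell_j^{-1/4}|z-\zeta|)^{1/2}$ for $z\in\DD$, $\zeta\in\TT$;
\item[(c)] $y|\nabla W(z)|\le Cn_j^{-1/4}$ for $z\in\DD$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $r=n_j/16$ and
$$
g(e^{i\theta})=\sqrt{2/r}\sum_{q=r+1}^{2r}\sin(4^q\theta),\qquad
X_j=e^{ig}-\int_\TT e^{ig}\,dm .
$$
The function $g$ is odd in $\theta$, $\int g^2dm=1$, and lacunarity gives
$\int g^4dm=3-3/(2r)$. Hence $\int e^{ig}dm=\int\cos g\,dm\in[1/2,5/8]$, and the
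bounds for $|X_j|$ follow.

Part (a) follows from \eqref{P2} with $N=4^r=2^{n_j/8}\ge\ell_{j-1}^{-4}$. The
Lipschitz constant of $\eta X_j$ is at most $C4^{2r}=C\ell_j^{-1/4}$, so (b)
follows from \eqref{P1}.

In (c) we may assume, by (a), that $y<\ell_{j-1}^3$. Then
$1/\ell_{j-1}\le Cr^{-1/2}/y$. Write $g=g_1+g_2+g_3$, where the three terms
contain the frequencies in $(0,1/y]$, $(1/y,r/y]$ and $(r/y,\infty)$,
respectively. We have $|g_2|\le Cr^{-1/2}\log r$, so dropping $g_2$ from
$\eta e^{ig}$ changes $y\nabla W$ by at most $Cr^{-1/2}\log r$. The functions
$\eta$ and $\varphi=\eta e^{ig_1}$ have Lipschitz constants at most
$Cr^{-1/2}/y$. By \eqref{P1} with $\zeta=z^*$, both $y|\nabla P[\eta](z)|$ and
$y|\nabla P[\varphi](z)|$ are at most $Cr^{-1/4}$. Finally, apply \eqref{P2} to
$\varphi$ and $\psi=e^{ig_3}-\int e^{ig_3}dm$, with $N>r/y$. This term
contributes at most $C/r$, and (c) is proved.
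\end{proof}

The second lemma provides the factors that carry the zeros.

\begin{lem}\label{blas}
There is an absolute constant $\eps\in(0,1)$, independent of $n_0$, with the
following property. Let $\cQ\subset\cD_j$, and for $Q\in\cQ$ let $Y_Q$ be a
finite sequence under $Q$ with $M(Y_Q)\le\eps s(Q)$. Then there is
$b\in H^\infty$ with zero sequence $\bigcup_QY_Q$ such that
\begin{enumerate}
\item[(a)] $b(0)=1$ and $|b|\le e^{K_j/10}$;
\item[(b)] $|\log|b(z)||+y|b'(z)/b(z)|\le CK_j\ell_j^{1/2}$ if
$|z-\zeta_Q|\ge\ell_j^{1/2}$ for all $Q\in\cQ$;
\item[(c)] $|b'(z)/b(z)|\le CK_j/t^2$ if $0<t\le\ell_j$ and $z$ is at distance
at least $t$ from the zeros of $b$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\ell=\ell_j$ and put
$$
h(w,z)=\frac{w+z}{w-z},\qquad B_a(z)=\frac{|a|}a\,\frac{a-z}{1-\bar az},\qquad
\mu_Q=\sum_{a\in Y_Q}\log\frac1{|a|}\le2\eps K_j\ell .
$$
Let $b=\prod_{Q\in\cQ}b_Q$, where
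$$
b_Q(z)=\exp\bigl(\mu_Q\,h((1+\ell)\zeta_Q,z)\bigr)\prod_{a\in Y_Q}B_a(z).
$$
Clearly $b(0)=1$. Moreover,
$$
\sum_{Q\in\cD_j}\ell\re h((1+\ell)\zeta_Q,z)\le
C\sum_{Q\in\cD_j}\frac{\ell(y+\ell)}{(y+\ell+|\zeta_Q-z^*|)^2}\le C,
$$
with $C$ independent of $n_0$. This gives (a) for a suitable $\eps$.

Off the segment $[a,a^*]$, differentiation with respect to $|a|$ shows that
$$
\log B_a(z)=-\frac12\int_{|a|}^1
\bigl[h(\tau a^*,z)+h(a^*/\tau,z)\bigr]\frac{d\tau}\tau .
$$
Thus $\log b_Q$ is an integral, against a positive measure of mass $\mu_Q$, of
differences $h(w,z)-h(w',z)$ with $w,w'$ within $10\ell$ of $\zeta_Q$. For
$|z-\zeta_Q|\ge\ell^{1/2}$ we obtain
$$
|\log|b_Q(z)||+y|b_Q'(z)/b_Q(z)|\le CK_j\ell^2/|z-\zeta_Q|^2 .
$$
Summation over $Q$ gives (b). Part (c) follows from
$|B_a'/B_a|\le2(1-|a|)/|z-a|^2$, the bound
$|\partial_zh((1+\ell)\zeta_Q,z)|\le C/\ell^2$, and $\sum\mu_Q\le2K_j$.
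\end{proof}

We take $n_0$ so large that $K_0\ge2/\eps$.

\section{Zero sequences}

\subsection{Finite unions}

\begin{theo}\label{main}
For a sequence $Z$ in $\DD$ the following are equivalent:
\begin{enumerate}
\item $Z$ is a finite union of Bloch zero sequences;
\item $Z$ is the zero sequence of a nonzero function in $\AL$;
\item $\kappa(Z)<\infty$;
\item $Z$ satisfies \eqref{T} for some $A$ and $A'$.
\end{enumerate}
The least possible number of sequences in {\rm(1)} is comparable to
$1+\kappa(Z)$.
\end{theo}

\begin{proof}
A product of $N$ Bloch functions satisfies $\log|f(z)|\le N\Lambda(1-|z|)+c'$.
So (1) implies (2), and by Proposition~\ref{nec} a union of $N$ Bloch zero
sequences has density at most $CN$. The same proposition shows that (2) implies
(3), and (3) implies (4) by Lemma~\ref{tree}. It remains to show that a sequence
satisfying \eqref{T} splits into at most $CA$ Bloch zero sequences.

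\smallskip
\emph{Step 1. Reduction to finite sequences.}
It suffices to prove the following for a finite sequence $Z$ in
$\{y\le\ell_0\}$ satisfying \eqref{T}. The sequence splits into an exceptional
class of mass at most $C(A+A')$ and at most $CA$ other classes, and each of the
latter is the zero sequence of a function $f$ with
\begin{equation}\label{goal}
\|f\|_{\cB}\le C,\qquad |f(0)|\asymp1 .
\end{equation}
Indeed, for an infinite $Z$, set aside the finitely many points with $y>\ell_0$
and apply this statement to initial segments of the remaining sequence. Along a
diagonal subsequence, the class of each point stabilizes and the functions
converge locally uniformly. By \eqref{goal} and Hurwitz's theorem, the limits are
nonzero Bloch functions whose zero sequences are the limit classes. The
exceptional class, together with the points set aside, is the zero sequence of a
Blaschke product.

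\smallskip
\emph{Step 2. The classes.}
Apply Lemma~\ref{pack}. The exceptional class consists of $Z_*$ and the parts
$Z_Q$ of level $0$. From now on we consider only parts of level at least $1$. We
say that $Z_Q$ is \emph{present} at an arc $R\subset Q$ if it contains a point
under $R$. It is then present at all arcs between $R$ and $Q$. At most two parts
are present at any arc.

We give the parts \emph{labels} in $\{1,\dots,15\}$, by induction on the level.
Let $j\ge1$ and $R\in\cD_{j-1}$. Consider the seven arcs of $\cD_{j-1}$ that are
at most three steps from $R$ along the circle. At most fourteen parts are present
at these arcs, and they have already been labelled. Choose a label carried by
none of them, and give it to all parts $Z_Q$ with $Q$ a child of $R$.

For $Q\in\cD_j$ choose a \emph{direction} $\omega_Q\in\{1,-1,i,-i\}$ with
\begin{equation}\label{dir}
\re\bigl(\omega_QX_j(\zeta_Q)\bigr)\le-\tfrac14 .
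\end{equation}
This is possible because $|X_j|\ge3/8$. Each point of $Z_Q$ has mass at most
$\ell_j\le\eps s(Q)/2$. So we can divide $Z_Q$ into at most $CA$ consecutively
numbered groups, each of mass at most $\eps s(Q)$. A class consists of all points
with a given label, a given direction and a given group number. There are at most
$CA$ classes.

\smallskip
\emph{Step 3. The function.}
Fix a class, and let $\omega$ be its direction. Let $\cQ_j$ be the set of arcs
$Q\in\cD_j$ that contribute a nonempty group $Y_Q$ to this class. Let $b_j$ be
the function given by Lemma~\ref{blas} for these groups. Let $E_j$ be the union
of the parents of the arcs in $\cQ_j$, and put
$$
\eta_j(\zeta)=\bigl(1-d(\zeta,E_j)/\ell_{j-1}\bigr)_+,\qquad
U_j=K_j\re\bigl(\omega P[\eta_jX_j]\bigr).
$$
Let $G_j$ be analytic with $\re G_j=U_j$. If $\cQ_j$ is empty we take $b_j=1$,
$\eta_j=0$ and $G_j=0$. The function
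$$
f=\prod_{j\ge1}e^{G_j}b_j
$$
has our class as its zero sequence. By Lemma~\ref{osc}(a),
$|\log|f(0)||\le C\sum_jK_j\ell_{j-1}\le C$.

We must prove that $y|f'(z)|\le C$. By the maximum principle we may assume that
$y\le\ell_0^3$. Fix such a point $z$, and define $l\ge0$ by
$$
\ell_{l+1}^3<y\le\ell_l^3 .
$$
If $j\ge l+2$, then $y\ge\ell_{j-1}^3\ge\ell_j^{1/2}$. Lemmas~\ref{osc}(a) and
\ref{blas}(b) give
\begin{equation}\label{tail}
|U_j|+y|G_j'|+|\log|b_j||+y|b_j'/b_j|\le CK_j\ell_{j-1},\qquad j\ge l+2,
\end{equation}
at the point $z$. For every $j$ we have
\begin{equation}\label{size}
|e^{G_j}b_j|\le e^{2.1K_j}.
\end{equation}
Since the $K_j$ grow with ratio $50$, it follows that
\begin{equation}\label{mod}
|f(z)|\le Ce^{4K_{l+1}}=Cn_{l+1}^{1/8}.
\end{equation}

\smallskip
\emph{Step 4. The slowly varying factors.}
We call an index $k\le l$ \emph{rough} if some $Y_Q$ with $Q\in\cQ_k$ has a point
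under the arc of $\cD_l$ containing $z^*$, or under one of its two neighbours. We
call $k=l+1$ rough if $|z-\zeta_Q|<\ell_k^{1/2}$ for some $Q\in\cQ_k$. No other
index is rough. Then
\begin{equation}\label{der}
f'=f\Bigl(\sum_jG_j'+\sum_{j\text{ not rough}}\frac{b_j'}{b_j}\Bigr)
+\sum_{k\text{ rough}}\frac f{b_k}\,b_k' .
\end{equation}

For $j\le l$, Lemma~\ref{osc}(b) with $\zeta=z^*$ gives
$y|G_j'(z)|\le CK_j\ell_l$. By Lemma~\ref{osc}(c),
$y|G_{l+1}'(z)|\le CK_{l+1}n_{l+1}^{-1/4}$.

Let $j\le l$ not be rough. Every zero $a$ of $b_j$ satisfies either
$1-|a|>\ell_l$ or $d(a^*,z^*)\ge\ell_l$. In both cases $|z-a|\ge\ell_l/2$, so
Lemma~\ref{blas}(c) gives $y|b_j'/b_j|\le CK_j\ell_l$. If $l+1$ is not rough,
Lemma~\ref{blas}(b) gives
$y|b_{l+1}'/b_{l+1}|\le CK_{l+1}\ell_{l+1}^{1/2}$.

Note that $\ell_l\le Cn_{l+1}^{-1/4}$. Using also \eqref{tail}, we see that $y$
times the expression in parentheses in \eqref{der} has modulus at most
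$CK_{l+1}n_{l+1}^{-1/4}$. By \eqref{mod}, the first term of \eqref{der}
contributes at most $Cn_{l+1}^{-1/8}\log n_{l+1}\le C$ to $y|f'(z)|$.

\smallskip
\emph{Step 5. The rough factors.}
We claim that for every rough index $k$,
\begin{equation}\label{well}
|(f/b_k)(z)|\le Ce^{-K_k/5}.
\end{equation}
Let $Q\in\cQ_k$ be an arc that makes $k$ rough. In both cases of the definition,
$|z-\zeta_Q|\le\ell_k^{1/2}$. Since $\eta_k(\zeta_Q)=1$, inequality \eqref{dir}
and Lemma~\ref{osc}(b) give
$$
U_k(z)\le-K_k/4+CK_k\ell_k^{1/8}\le-K_k/4+C .
$$
By \eqref{size}, the product of the factors with $j<k$ has modulus at most
$e^{2.1K_k/49}\le e^{K_k/20}$. By \eqref{tail}, the product of those with
$j\ge l+2$ is bounded.

It remains to consider $k<j\le l+1$. In this case $k\le l$, so $Z_Q$ is present
at an arc of $\cD_l$ that contains $z^*$ or is adjacent to the arc containing
$z^*$. Hence $Z_Q$ is present at an arc $R\in\cD_{j-1}$ with the same property.
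The parts indexed by $\cQ_j$ carry the same label as $Z_Q$. By the labelling
rule, the arcs that form $E_j$ are at least four steps from $R$. Thus
$d(z^*,E_j)\ge2\ell_{j-1}$, and $\eta_j$ vanishes within distance $\ell_{j-1}$ of
$z^*$. The bound for the Poisson kernel gives
$$
|U_j(z)|\le CK_j\,y/\ell_{j-1}\le CK_j\ell_{j-1}^2 .
$$
Also, Lemma~\ref{blas}(b) applies and gives
$|\log|b_j(z)||\le CK_j\ell_j^{1/2}$. These bounds are summable in $j$, and
\eqref{well} follows.

By Lemma~\ref{blas}(a) and Cauchy's estimate, $y|b_k'(z)|\le e^{K_k/10}$. So the
last sum in \eqref{der} contributes at most $C\sum_ke^{-K_k/10}\le C$ to
$y|f'(z)|$. This proves \eqref{goal} and the theorem.
\end{proof}

\subsection{Blaschke sets}

A nonempty set $S\subset\DD$ is a \emph{Blaschke set} for $\cB$ if every Bloch
zero sequence whose points lie in $S$ has finite mass. For this property it makes
no difference whether we consider one zero sequence or a finite union of them.

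\begin{theo}\label{bset}
The set $S$ is a Blaschke set for $\cB$ if and only if
$$
\int_\TT\Lambda(\dist(\zeta,S))\,dm(\zeta)<\infty .
$$
Here $\dist$ is the Euclidean distance and $\Lambda(0)=\infty$.
\end{theo}

\begin{proof}
Let $T_S$ be the tree of arcs that have a point of $S$ under them, and let $H_j$
be the union of its arcs of level $j$. On $H_j$ we have
$\dist(\zeta,S)\le8\ell_j$. If $\dist(\zeta,S)<\ell_j$, then $\zeta$ lies in an
arc of $T_S\cap\cD_j$ or in a neighbour of such an arc. Since
$s(T_S)=\sum_jK_jm(H_j)$ and $K_j=50^jK_0\asymp\Lambda(\ell_j)$, the integral is
finite if and only if $s(T_S)<\infty$.

Suppose that $s(T_S)<\infty$, and let $Z$ be a Bloch zero sequence in $S$. Apply
\eqref{T} to finite trees increasing to $T_S$. This gives $M(Z)<\infty$.

Suppose that $s(T_S)=\infty$. For each $Q\in T_S$ choose a point $a_Q\in S$ under
$Q$, and repeat it so that its total mass lies in $[s(Q),2s(Q)]$. The resulting
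sequence $Z$ has no limit points in $\DD$ and has infinite mass. If $a_Q$ belongs
to an arc of a tree $T$, then $Q\in T$. Hence $M(Z(T))\le2s(T)$. By
Theorem~\ref{main}, $Z$ is a finite union of Bloch zero sequences, and one of them
has infinite mass.
\end{proof}

\subsection{The zeros of a single function}

Let $\tau_z(w)=(z-w)/(1-\bar zw)$, and let $\rho(z,w)=\tanh^{-1}|\tau_z(w)|$ be
the hyperbolic distance. Then $\|f\|_{\cB}$ is the Lipschitz constant of $f$ with
respect to $\rho$. Let $Z$ be a nonempty sequence and let
$\nu_Z=\sum_{a\in Z}\delta_a$. For a continuous $\varphi\ge0$ and $0<r<1$, the
Jensen mean of $\varphi$ is
$$
J_{w,r}\varphi=\exp\Bigl(\int_\TT\log\varphi(\tau_w(r\zeta))\,dm(\zeta)
-\sum_{a\in Z}\log^+\frac r{|\tau_w(a)|}\Bigr).
$$
Define
$$
\varphi_0(z)=\rho(z,Z),\qquad
\varphi_{n+1}(z)=\inf_{w\in\DD,\ 0<r<1}
\bigl[\rho(z,w)+J_{w,r}\varphi_n\bigr].
$$
Each $\varphi_n$ is $1$-Lipschitz with respect to $\rho$. Taking $w=z$ and
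$r\to0$ shows that $\varphi_{n+1}\le\varphi_n$. Let
$\varphi_Z=\lim_n\varphi_n$.

\begin{theo}\label{single}
The sequence $Z$ is a Bloch zero sequence if and only if $\varphi_Z\not\equiv0$.
Moreover,
$$
\varphi_Z(z)\asymp\sup\{|f(z)|:\ \|f\|_{\cB}\le1,\ f\text{ vanishes on }Z\},
\qquad z\in\DD,
$$
where vanishing is understood with multiplicities.
\end{theo}

The proof rests on the following lemma. The kernel $V_a$ used in it is Luecking's
\cite{Lu}, and the idea of dividing out zeros in this way goes back to Horowitz
\cite{Ho}. What has to be added is control of the derivative.

\begin{lem}\label{relax}
Let $\varphi\ge0$ be $1$-Lipschitz with respect to $\rho$, and let
$\varphi(0)>0$. Suppose that $u=\log\varphi$ is subharmonic and that
$\Delta u\ge2\pi\nu_Z$. Then there is a function $f$ with zero sequence $Z$ such
that $\|f\|_{\cB}\le C$ and $|f(0)|\ge\varphi(0)$.
\end{lem}

\begin{proof}
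Let $\lambda=\frac1{2\pi}\Delta u-\nu_Z\ge0$ and
$$
e(t)=\log\frac1t-\frac{1-t^2}2\ge\frac{(1-t^2)^2}4,\qquad
E(z)=\int_\DD e(|\tau_z(a)|)\,d\lambda(a).
$$
Let $dA$ be normalized area measure. Integrate Jensen's formula for
$u\circ\tau_z$ against $2r\,dr$, and use the concavity of the logarithm together
with $\int_\DD\rho(0,w)\,dA(w)=1$. For $\varphi(z)>0$ this gives
$$
u(z)+E(z)\le\int_\DD u\circ\tau_z\,dA\le\log(\varphi(z)+1).
$$
In particular,
\begin{equation}\label{E}
0\le E(z)\le1/\varphi(z),
\end{equation}
and $\int(1-|a|)^2d\lambda(a)<\infty$. Put
$$
V_a(z)=\frac{|z|^2(1-|a|^2)^2}{2|1-\bar az|^2},\qquad
V=\int_\DD V_a\,d\lambda(a).
$$
A direct computation shows that
$$
V_a(z)-e(|\tau_z(a)|)=\log|\tau_z(a)|
+\frac{1-|a|^2}2\re\frac{1+\bar az}{1-\bar az}.
$$
For $z$ in a compact set, the left side is $O((1-|a|)^2)$ as $|a|\to1$. Hence
$V-E$ is subharmonic, with Laplacian $2\pi\lambda$. Consequently there is an
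analytic function $f$ with zero sequence $Z$ such that
$$
\log|f|=u+E-V\qquad\text{on the dense set }\{\varphi>0\}.
$$
We obtain $|f(0)|\ge\varphi(0)$ and $|f|\le(\varphi+1)e^{-V}$.

Fix $z$, put $R=\varphi(z)$, and let $\Omega=\{w:\rho(z,w)<1\}$. Let $R_0\ge4$ be
a large absolute constant. If $R\le R_0$, then $|f|\le R_0+2$ on $\Omega$, and
Cauchy's estimate gives $y|f'(z)|\le C$.

Let $R>R_0$. Then $f$ has no zeros in $\Omega$. The oscillations of $u$ and $E$
on $\Omega$ are at most $C/R$, by the Lipschitz condition and \eqref{E}. The
oscillation of $V$ on $\Omega$ is at most
$$
C\int_\DD\frac{y\,(1-|a|^2)^2}{|1-\bar az|^3}\,d\lambda(a)
\le C\sum_{q\ge0}2^{-q}v_q,\qquad
v_q=\int_{\Gamma_q}\frac{(1-|a|^2)^2}{|1-\bar az|^2}\,d\lambda(a),
$$
where $\Gamma_q=\{a\in\DD:2^qy\le|1-\bar az|<2^{q+1}y\}$. The set $\Gamma_q$ is
empty unless $2^qy<2$.

Suppose that $2^q\le R$. Take $z_q\in[0,z]$ with $1-|z_q|=\min(1,2^qy)$. Then
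$\rho(z,z_q)\le\frac12\log(2R)$, so $\varphi(z_q)\ge R/2$. For $a\in\Gamma_q$ we
have $|1-\bar az_q|\le3\cdot2^qy$, and therefore
$$
1-|\tau_{z_q}(a)|^2\ge\frac{1-|a|^2}{18\,|1-\bar az|}.
$$
By \eqref{E}, $v_q\le CE(z_q)\le C/R$. Terms with $2^q>R$ occur only when
$y<1/2$, and their sum is then at most $R^{-1}\sum_qv_q\le8V(z)/R$.

Thus the harmonic function $\log|f|$ has oscillation at most $C(1+V(z))/R$ on
$\Omega$. It follows that
$$
y|f'(z)|\le C|f(z)|\,\frac{1+V(z)}R\le C(1+V(z))e^{-V(z)}\le C .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{single}]
Suppose that $\|f\|_{\cB}\le1$ and that $f$ vanishes on $Z$. Then
$|f|\le\varphi_0$, and Jensen's formula gives $|f(w)|\le J_{w,r}|f|$. By
induction $|f|\le\varphi_n$ for all $n$, so $|f|\le\varphi_Z$.

Conversely, suppose that $\varphi_Z(z_0)>0$. The function $\varphi_Z$ is
$1$-Lipschitz, and monotone convergence gives
$\varphi_Z(z)\le J_{z,r}\varphi_Z$ for all $z$ and $r$. Hence $\log\varphi_Z$ is
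subharmonic. Let $a$ occur $p$ times in $Z$. Taking $r=1/2$, we get
$\log\varphi_Z(z)\le p\log|z-a|+O(1)$ near $a$. Therefore
$\Delta\log\varphi_Z\ge2\pi\nu_Z$. Apply Lemma~\ref{relax} to
$\varphi_Z\circ\tau_{z_0}$ and $\tau_{z_0}(Z)$. By M\"obius invariance we obtain
$f$ with zero sequence $Z$ such that $\|f\|_{\cB}\le C$ and
$|f(z_0)|\ge\varphi_Z(z_0)$.
\end{proof}

\begin{cor}
Every subsequence of a Bloch zero sequence is a Bloch zero sequence.
\end{cor}

\begin{proof}
If a nonzero $f$ with $\|f\|_{\cB}\le1$ vanishes on a nonempty sequence $Z$, then
$\varphi_Z\ge|f|$. The empty sequence is the zero sequence of the constant $1$.
\end{proof}

We end with an example showing that finite unions cannot be omitted from
Theorem~\ref{main}, whatever bound is imposed on the density.

\begin{example}
There is a sequence of density zero on which no nonzero Bloch function vanishes.
There is also a Bloch zero sequence of positive density.
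\end{example}

\noindent{\it Construction.}
Let $Z_1$ consist of the points $(1-\ell_j)\zeta_Q$, where $Q\in\cD_j$ and
$j\ge0$. For a finite set $F$,
$$
M(Z_1\cap S_F)\le\int_\TT\#\{j:\ d(\zeta,F)\le2\ell_j\}\,dm(\zeta).
$$
Since $\#\{j:t\le2\ell_j\}=o(\Lambda(t))$ as $t\to0$, estimate \eqref{entr} gives
$\kappa(Z_1)=0$. The circles $|z|=1-\ell_j$ lie within a bounded hyperbolic
distance of $Z_1$. So a Bloch function vanishing on $Z_1$ is uniformly bounded on
these circles, and hence in $\DD$. As $M(Z_1)=\infty$, it vanishes identically.

Next let $Z_2$ be obtained by repeating each point of $Z_1$ of level $j$ exactly
$\lceil K_j\rceil$ times. It satisfies \eqref{T} with $A=2$. If $F$ is the set of
endpoints of the arcs of $\cD_j$, then $M(Z_2\cap S_F)\ge K_j$ and
$\Entr_\Lambda(F)\le32K_j$. Hence $\kappa(Z_2)\ge1/32$. By Theorem~\ref{main},
$Z_2$ is a finite union of Bloch zero sequences. The density is subadditive, so
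one of them has positive density.\hfill$\Box$

\end{document}
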